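\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf Sharp lifetime of the normal form dynamics at the\\ symmetry-breaking bifurcation in the\\ nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Near the pitchfork bifurcation of a symmetric bound state, the nonlinear Schr\"odinger equation reduces to a Duffing equation. We show that its periodic orbits of size $\e$ persist up to times $\exp[(2E\tau-o(1))/\e]$, where $E$ is the frequency of the bound state and $\tau$ is the distance from the real time axis to the poles of the orbit. We also show that this exponent is exact: it gives the rate of radiation for the cubic and all higher odd powers, and the damping time for the quintic and higher powers. The linearization is assumed to have no internal modes or threshold resonances. The nonvanishing of the radiation is proved, with no Fermi golden rule or genericity hypothesis.
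\end{abstract}

\section{Introduction}

The subject of this paper is the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
i\Psi_t=-\Psi_{xx}+V(x)\Psi-f(\Psi),\qquad f(\Psi)=|\Psi|^{2p}\Psi,\qquad x\in\R,\quad p\in\mathbb N,
\end{equation}
with a real even potential, typically a double well. Let $e^{iEt}\phi(x)$, $E>0$, be a standing wave with a positive even profile $\phi\in H^2(\R)$. The linearization at this wave is $\cL(u+iw)=L_-w-iL_+u$, where
$$
L_+=-\partial_x^2+V+E-(2p+1)\phi^{2p},\qquad L_-=-\partial_x^2+V+E-\phi^{2p}.
$$
We write $\langle\cdot,\cdot\rangle$ for the $L^2$ product and make the following assumptions.
\begin{enumerate}
\item[(H1)] $|V(x)|\le Ce^{-d_V|x|}$ for some $d_V>\sqrt E$.
\item[(H2)] $L_+$ has exactly one negative eigenvalue, and its kernel is spanned by an odd function $\psi$.
\item[(H3)] $N':=2\langle\phi,\phi_E\rangle>0$, where $\phi_E$ is the even solution of $L_+\phi_E=-\phi$.
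\item[(H4)] The complexification of $\cL$ has no nonzero eigenvalues, and $\cL g=\pm iEg$ has no nonzero bounded solutions.
\end{enumerate}
Condition (H2) places $\phi$ at the symmetry-breaking point. Let $\chi$ be the odd solution of $L_-\chi=\psi$, and scale $\psi$ so that $\langle\chi,\psi\rangle=1$. Let $\psi_2$ be the even solution of $L_+\psi_2=p(2p+1)\phi^{2p-1}\psi^2$, and put
\begin{gather*}
\mathcal Q=2\langle L_+\psi_2,\psi_2\rangle+\frac{p(4p^2-1)}3\int\phi^{2p-2}\psi^4dx,\\
\alpha=-\frac{\|\psi\|_{L^2}^2+2\langle\phi,\psi_2\rangle}{N'},\qquad \beta=-\mathcal Q-\alpha^2N'.
\end{gather*}
The last assumption is
\begin{enumerate}
\item[(H5)] $\beta\ne0$.
\end{enumerate}
Section 2.4 verifies (H1)--(H5) for a class of widely separated wells and every $p\in\mathbb N$.

A function close to $e^{i\R}\phi$ in $H^1$ has coordinates $(\theta,A,B,M,\eta)$, constructed in Section 2.2, in which
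\begin{equation}\label{coord}
\Psi=e^{i\theta}\big[\phi+A\psi+iB\chi+\eta+O_{H^1}(A^2+|AB|+|M|)\big].
\end{equation}
Here $M$ measures the excess of power and $\eta$ lies in the continuous spectral subspace of $\cL$. Suppose that $\|\Psi\|_{L^2}^2-\|\phi\|_{L^2}^2=\mu\e^2$ with $\mu\in\R$ fixed, and set $(A,B,M)=(\e a,\e^2b,\e^2m)$. In the slow time $T=\e t$, the normal form and its energy are
\begin{equation}\label{duffing}
a'=b,\qquad b'=\alpha\mu a-\beta a^3,\qquad h=b^2-\alpha\mu a^2+\tfrac12\beta a^4 .
\end{equation}

The stationary bifurcation was analysed by Kirr, Kevrekidis \& Pelinovsky \cite{KKP}. Pelinovsky \& Phan \cite{PP} derived \eqref{duffing} and justified it, with a remainder $O(\e^2)$, for times $O(\e^{-1})$, that is, for a bounded number of periods. For widely separated wells, Marzuola \& Weinstein \cite{MW} and Goodman, Marzuola \& Weinstein \cite{GMW} proved shadowing of periodic orbits over many periods, and Curran {\em et al.} \cite{Curran} recently treated the cubic--quintic equation. Cuccagna \& Maeda \cite{CM1} reached times of any polynomial order in the related problem of a minimal mass ground state in $\R^3$, under a spectral condition of the type (H4). For confining multiple wells, which have no continuous spectrum, Bambusi \& Sacchetti \cite{BS} constructed a manifold that is almost invariant for exponentially long times.

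These results bound the lifetime of the oscillations from below. It was conjectured in \cite{MW} that radiation eventually damps them. We find the time scale on which this happens.

Up to translation and sign, the nonconstant periodic solutions $a(T)$ of \eqref{duffing} are
$$
\mathsf k\Lambda\sqrt{2/\beta}\,\operatorname{cn}(\Lambda T,\mathsf k),\qquad
\Lambda\sqrt{2/\beta}\,\operatorname{dn}(\Lambda T,\mathsf k),\qquad
\mathsf k\Lambda\sqrt{-2/\beta}\,\operatorname{sn}(\Lambda T,\mathsf k),
$$
where $\alpha\mu/\Lambda^2$ equals $2\mathsf k^2-1$, $2-\mathsf k^2$ and $-1-\mathsf k^2$, respectively. The distance from the real axis to their poles is
\begin{equation}\label{tau}
\tau(h)=\Lambda^{-1}\mathbf K\big(\sqrt{1-\mathsf k^2}\big),
\end{equation}
where $\mathbf K$ is the complete elliptic integral of the first kind. Fix a closed annulus $\cK$ in the $(a,b)$-plane filled by such orbits, with energies $h\in[h_-,h_+]$. Fix $h_0\in(h_-,h_+)$ and $C_0>0$. We consider all initial data \eqref{coord} such that
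\begin{equation}\label{data}
\|\Psi_0\|^2_{L^2}=\|\phi\|^2_{L^2}+\mu\e^2,\qquad (a,b)\in\cK,\qquad h(a,b)=h_0,\qquad \|\eta\|_{H^1}\le C_0\e^2 .
\end{equation}
Write $h(t)=h(a(t),b(t))$, and let $T_\e\le\infty$ be the first time at which $(a,b)$ reaches $\partial\cK$.

\begin{theorem}\label{main}
Assume {\rm (H1)--(H5)} and let $\delta>0$. There is $C>0$ such that the following holds for all small $\e$ and all data \eqref{data}.

{\rm (i)} Let $p\ge1$. For $0\le t\le\exp[(2E\tau(h_0)-\delta)/\e]$, the solution exists and satisfies
$$
|h(t)-h_0|\le C\e,\qquad \|\eta(t)\|_{H^1}\le C\e^2 .
$$
On every subinterval of length $1/\e$, $(a,b)$ stays within $C\sqrt\e$ of a solution of \eqref{duffing} with energy $h_0$.

{\rm (ii)} Let $p\ge2$. Then $T_\e\le\exp[(2E\max_{[h_-,h_+]}\tau+\delta)/\e]$.

{\rm (iii)} Let $p\ge2$, and take a family of data with $\|\eta(0)\|_{H^1}=o(\e^2)$. Then $h(T_\e)=h_-$ for small $\e$, and
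$$
\lim_{\e\to0}\e\log T_\e=2E\max_{[h_-,h_0]}\tau .
$$
\end{theorem}

For example, let $\mu=0$, $\beta>0$ and $p\ge2$. By (iii), the amplitude of $A$ first falls to a fixed fraction $A_1$ of its initial value at the time $\exp[(2E\,\mathbf K(1/\sqrt2)+o(1))/(\sqrt\beta A_1)]$.

The second theorem shows that the same exponent governs the growth of the remainder for every $p$, including the cubic case.

\begin{theorem}\label{rate}
Assume {\rm (H1)--(H5)} and $p\ge1$. For each small $\delta>0$ and all small $\e$, there is a map $\Gamma(A,B,M)=O_{H^1}(\e^4)$, with values in the continuous spectral subspace, such that $Z=\eta-\Gamma(A,B,M)$ satisfies
$$
t\,e^{-(2E\tau(h_0)+\delta)/\e}\le\sup_{0\le t'\le t}\|Z(t')\|_{H^1}^2\le C\|Z(0)\|_{H^1}^2+t\,e^{-(2E\tau(h_0)-\delta)/\e}
$$
for all data \eqref{data} and all $e^{\delta/\e}\le t\le e^{(2E\tau(h_0)-\delta)/\e}$.
\end{theorem}

Conditions (H1) and (H4) are not needed on the short time scale of \cite{PP}, and we do not treat orbits on separatrices. We do not prove Theorem \ref{main}(ii),(iii) for $p=1$. In that case our virial estimate at large spatial scales requires an exponentially small remainder, so Theorem \ref{rate} stops a factor $e^{\delta/\e}$ short of the expected damping time.

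The proof draws on several known ideas. Exponentially accurate slow manifolds are constructed in \cite{GL,KW}, and the role of complex singularities of the slow motion is classical \cite{Nei,Van}. The inner equation at a pole was used for breathers by Segur \& Kruskal \cite{SK}, and rigorously by Gomide {\em et al.} \cite{GGSZ}, who show that the resulting Stokes constant is nonzero for generic nonlinearities. Our local decay estimate follows the virial method of Kowalczyk, Martel \& Mu\~noz \cite{KMM}, combined with Kato smoothing as in Cuccagna \& Maeda \cite{CM2}.

Two steps appear to be new. First, in the limit $\e\to0$ the radiation amplitude becomes an analytic function of the frequency. Its continuation to zero frequency is a nonzero multiple of $\lim_{x\to\infty}e^{\sqrt Ex}\psi(x)\neq0$, so it cannot vanish on an interval. Second, a virial estimate on an exponentially large spatial scale turns this fact into an upper bound for the lifetime.

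Section 2 contains the linear estimates and the modulation equations. Section 3 constructs approximate periodic solutions and proves that they radiate. Section 4 deals with exact solutions and proves Theorems \ref{main} and \ref{rate}.

\section{Modulation equations at the bifurcation point}

For $d\in\R$, let $X_d$ be the space with norm $\|e^{d|x|}g\|_{H^1}$, so that $X_d\cdot X_{d'}\subset X_{d+d'}$. Whenever we complexify or take Fourier coefficients in time, we identify $u$ with the pair $(u,\bar u)$ and treat its components as independent. The first component is denoted by a superscript $(1)$. With $\sigma_3={\rm diag}(1,-1)$, we then have
$$
\cL=-i\sigma_3(-\partial_x^2+E+\cW),\qquad \cW=V-f'(\phi),\qquad f'(\phi)=\phi^{2p}\begin{pmatrix}p+1&p\\p&p+1\end{pmatrix}.
$$
We also put $\cN(v)=f(\phi+v)-f(\phi)-f'(\phi)v$.

\subsection{Linearized operator}

By (H2) and (H3), the generalized kernel of $\cL$ is spanned by $i\phi,\phi_E,\psi,i\chi$. These functions lie in $X_d$ for all $d<\sqrt E$. The complementary spectral projection $P_c$ has range
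$$
\{u+iw:\ \langle\phi,u\rangle=\langle\chi,u\rangle=\langle\phi_E,w\rangle=\langle\psi,w\rangle=0\}.
$$
We have $L_-\ge0$ with kernel spanned by $\phi$. Since $\langle L_+^{-1}\phi,\phi\rangle<0$, the form of $L_+$ is nonnegative on $\phi^\perp$ and vanishes there only on multiples of $\psi$ (see \cite{We}). The constraints exclude both null directions, so
\begin{equation}\label{coercive}
Q(u+iw):=\langle L_+u,u\rangle+\langle L_-w,w\rangle\asymp\|u+iw\|^2_{H^1}\quad\text{on }{\rm Ran}\,P_c .
\end{equation}

\begin{lemma}\label{resolvent}
{\rm (a)} The operator $\cR(\omega)=(-i\omega-\cL)^{-1}P_c$ is holomorphic from $L^1$ to $H^1$ for $|\omega|<E$, and from $X_d$ to $X_d$ for $|\omega|<E-d^2$, $d\ge0$.

{\rm (b)} Let $\omega_*>0$, and let $d>0$ and $e_*>0$ be small enough. For real $|e|\le e_*$, the operator
$$
R(\omega,e)=(-\partial_x^2+E+e+\cW-\omega\sigma_3)^{-1}
$$
extends from the interior of the set $\{\Im\omega\ge0,\ |\omega|\ge\omega_*\}$ to the whole set. It is uniformly bounded from $L^1$ to $X_{-d}$, and norm continuous in $(\omega,e)$ from $X_d$ to $X_{-d}$. It remains a left inverse on compactly supported $H^2$ functions.
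\end{lemma}

\begin{proof}
(a) By (H4), $\cR$ is holomorphic from $H^{-1}\supset L^1$ to $H^1$ for $|\omega|<E$. For the weighted bound, move $\cW$ to the right-hand side of the equation. The kernel of $(-\partial_x^2+E-\omega\sigma_3)^{-1}$ decays at a rate at least $\sqrt{E-|\omega|}$.

(b) Let $\delta_0$ be the Dirac potential. The inverse $\mathcal G$ of $-\partial_x^2+E+e+\delta_0-\omega\sigma_3$ is diagonal, with kernels
$$
\frac i{2k}\big(e^{ik|x-x'|}-e^{ik(|x|+|x'|)}\big)+\frac{e^{ik(|x|+|x'|)}}{1-2ik},\qquad k^2=\pm\omega-E-e,\quad\Im k\ge0 .
$$
They are continuous in $k$ and bounded by $C(1+\min(|x|,|x'|))/(1+|k|)$, and their $x$-derivatives are uniformly bounded. Hence $\mathcal G(\cW-\delta_0)$ is compact on $e^{d|x|/2}C_0(\R)$, is norm continuous in $(\omega,e)$, and tends to zero as $|\omega|\to\infty$.

Let $e=0$, and let $g$ lie in the kernel of $1+\mathcal G(\cW-\delta_0)$. Then $g$ is bounded and $\cL g=-i\omega g$. A component with $\Im k>0$ decays exponentially. A component with real $k\ne0$ equals $c_\pm e^{ik|x|}$ near $\pm\infty$, up to exponentially decaying terms, and $c_\pm=0$ because $\Im(\bar g\cdot g_x)$ is constant. Thus either $g\in L^2$ or $\omega=\pm E$, and (H4) gives $g=0$.

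By the Fredholm alternative and compactness in $\omega$, the inverse is uniformly bounded, also for small $e$. The assertions follow from $R=(1+\mathcal G(\cW-\delta_0))^{-1}\mathcal G=\mathcal G(1-(\cW-\delta_0)R)$.
\end{proof}

\subsection{Decomposition and normal form}

Write $\Psi=e^{i\theta}(\phi+v)$, where $\theta$ is fixed by $\langle\phi_E,\Im v\rangle=0$. Decompose
$$
v=A\psi+iB\chi+\xi\phi_E+z,\qquad z=P_cz,\qquad M=N'\xi+\|\psi\|_{L^2}^2A^2 .
$$
With $\gamma=\dot\theta-E$ and $g=i\cN(v)-i\gamma v$, equation \eqref{NLS} reads $v_t=\cL v-i\gamma\phi+g$. Equivalently,
\begin{gather*}
\gamma=\frac{\xi\langle\phi_E,\phi\rangle+\langle\phi_E,\Re\cN(v)\rangle}{\langle\phi_E,\phi+\Re v\rangle},\qquad z_t=\cL z+P_cg,\\
\dot A=B+\langle\chi,\Re g\rangle,\qquad \dot B=\langle\psi,\Im g\rangle,\qquad N'\dot\xi=2\langle\phi,\Re g\rangle .
\end{gather*}
Give $A,B,M,\eta$ the weights $1,2,2,4$. In this subsection, a subscript $j$ on $v,g,\gamma,z$ denotes the part of weight $j$. Define $\eta$ by
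$$
z=z_2+z_3+\eta,\qquad z_2=-\cL^{-1}P_cg_2,\qquad z_3=\cL^{-1}(B\partial_Az_2-P_cg_3).
$$
The definition is recursive, since $g_2=iA^2L_+\psi_2$ and $g_3$ involves only $z_2$ and $Y:=(A,B,M)$.

\begin{lemma}\label{nf}
In these coordinates,
\begin{equation}\label{system}
\dot Y=F_0(Y)+F(Y,\eta),\qquad \eta_t=\cL\eta+G(Y,\eta),\qquad F_0(Y)=(B,\ \alpha MA-\beta A^3,\ 0).
\end{equation}
The maps $F,G,\gamma$ are analytic near the origin of $\R^3\times X_d$ for $0\le d<\sqrt E$. The monomials in $F_A$ and $G$ have weight at least $4$, and those in $F_B$ and $F_M$ have weight at least $5$. Every monomial in $F$ or $G$ that contains $\eta$ has weight at least $5$.
\end{lemma}

\begin{proof}
Analyticity is clear from the formulas. The choice of $z_2,z_3$ removes the weights $2$ and $3$ from $G$. The last assertion holds because $g$ is at least quadratic in $v$.

The map $\mathcal Tv(x)=\overline{v(-x)}$ commutes with $\cN$ and anticommutes with $i$ and $\cL$. By induction, $\gamma_3=0$, $\mathcal Tv_j=(-1)^jv_j$ for $j\le3$, and $\mathcal Tg_j=-(-1)^jg_j$ for $j\le4$. Hence $g_2$ and $g_4$ do not contribute to $\dot B$ and $\dot\xi$, and $g_3$ does not contribute to $\dot A$. Since $\Re g_2=0$, only the weight $3$ parts of $\dot M$ and $\dot B$ remain to be computed.

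We have $\Re g_3=-2pAB\phi^{2p-1}\psi\chi$ and $2p\langle\phi^{2p}\psi,\chi\rangle=\langle(L_--L_+)\psi,\chi\rangle=\|\psi\|_{L^2}^2$. Thus $\dot M$ has no term of weight $3$. Next, $u_2=\xi\phi_E+z_2$ is even and solves $L_+u_2=A^2L_+\psi_2-\gamma_2\phi$. Therefore
\begin{equation}\label{u2}
u_2=\gamma_2\phi_E+A^2\psi_2,\qquad M=2\langle\phi,u_2\rangle+\|\psi\|_{L^2}^2A^2=N'(\gamma_2-\alpha A^2),
\end{equation}
and
\begin{align*}
\langle\psi,\Im g_3\rangle&=2A\langle L_+\psi_2,u_2\rangle+\frac{p(4p^2-1)}3A^3\int\phi^{2p-2}\psi^4dx-\gamma_2A\|\psi\|^2_{L^2}\\
&=\mathcal QA^3+\alpha N'\gamma_2A=\alpha MA-\beta A^3 .\qedhere
\end{align*}
\end{proof}

System \eqref{system} is reversible under $(A,B,M,\eta)\mapsto(A,-B,M,\bar\eta)$. It commutes with the reflection $\mathcal P$, which acts by $x\mapsto-x$ on functions and by $(A,B,M)\mapsto(-A,-B,M)$.

\subsection{Power and energy}

\begin{lemma}\label{conserved}
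For the data \eqref{data}, the solution exists as long as $(a,b)\in\cK$, and during this time
\begin{equation}\label{balance}
m=\mu+O(\e),\qquad\|\eta\|_{H^1}\lesssim\e^2,\qquad h(t)+\e^{-4}Q(\eta(t))=h_0+\e^{-4}Q(\eta(0))+O(\e).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $A=O(\e)$ and $|B|+|M|+\|\eta\|_{H^1}=O(\e^2)$, as is the case at $t=0$. Then $\|\Psi\|_{L^2}^2=\|\phi\|_{L^2}^2+M+O(\e^3)$. The action
$$
\mathcal A[\Psi]=\int\Big(|\Psi_x|^2+(V+E)|\Psi|^2-\frac{|\Psi|^{2p+2}}{p+1}\Big)dx
$$
is also conserved. Put $u=u_2+\Re\eta$. Up to $O(\e^5)$, the difference $\mathcal A[\Psi]-\mathcal A[\phi]$ equals
$$
B^2+\langle L_-\Im\eta,\Im\eta\rangle+\langle L_+u,u\rangle-2A^2\langle L_+\psi_2,u\rangle-\frac{p(4p^2-1)}6A^4\int\phi^{2p-2}\psi^4dx .
$$
By \eqref{u2} and $\langle\phi,\Re\eta\rangle=0$, this is
$$
B^2+Q(\eta)-\tfrac12N'\gamma_2^2-\tfrac12\mathcal QA^4=B^2-\alpha MA^2+\tfrac12\beta A^4-\frac{M^2}{2N'}+Q(\eta).
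$$
Now \eqref{coercive} and a continuity argument give \eqref{balance}. The $H^1$ bound continues the solution.
\end{proof}

\subsection{Widely separated wells}

Let $V_0$ be smooth, even and compactly supported. Assume that $-\partial_x^2+V_0$ has exactly one eigenvalue $-E_0$ and no resonance at zero, and put $V(x)=V_0(x-x_0)+V_0(x+x_0)$. By \cite{KKP} (see also \cite[Section 3.2]{PP}), for large $x_0$ the symmetric branch has a point satisfying (H2) and (H3), with $E\to E_0$ and $\|\phi\|_{L^\infty}\to0$ as $x_0\to\infty$. At this point, $\beta$ has the sign of $1+3p-p^2\ne0$. Thus only (H4) has to be checked.

\begin{lemma}
Condition {\rm (H4)} holds at this point if $x_0$ is large.
\end{lemma}

\begin{proof}
The maximum principle gives $\phi(x)\lesssim\|\phi\|_{L^\infty}e^{-c||x|-x_0|}$. Also, $\phi\ge\frac12\|\phi\|_{L^\infty}$ on an interval of fixed length near $x_0$, because $|\phi''|\lesssim\|\phi\|_{L^\infty}$. Since $L_+\ge0$ on odd functions, the test function $\phi\tanh x$ gives $2p\int\phi^{2p+2}\tanh^2x\,dx\le\int\phi^2\operatorname{sech}^4x\,dx$. Hence $\|\phi\|^{2p}_{L^\infty}\lesssim e^{-cx_0}$.

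At energy $-\varkappa^2$, the right Jost solution for $V_0$ equals $(we^{-\varkappa x}-\tilde we^{\varkappa x})/(2\varkappa)$ to the left of the well. Here $w,\tilde w$ are entire in $\varkappa$, $w(0)=\tilde w(0)\ne0$, and the only zero of $w$ on $[0,\infty)$ is the simple zero $\sqrt{E_0}$. The Wronskian of the Jost solutions for $V$ is
$$
W=\big(w^2-\tilde w^2e^{-4\varkappa x_0}\big)/(2\varkappa).
$$
For $0\le\varkappa^2\le\frac34E_0$ we have $|\tilde w/w|\le e^{C\varkappa}$, so $W\gtrsim1$. The same formula shows that $-\partial_x^2+V$ has exactly two eigenvalues, both tending to $-E_0$. For $\varkappa=-ik$ with $k$ real, we have $|W|\ge2|k|$, and $|W-W(0)|\lesssim x_0^2|k|$ if $|k|\le1$. Thus $|W|\gtrsim x_0^{-2}$. The kernel of $(-\partial_x^2+V-k^2)^{-1}$ is therefore bounded by a fixed power of $x_0+|x|+|x'|$, uniformly for $k^2\ge-\frac34E_0$.

Let $g$ solve $(-\partial_x^2+V+E-\omega\sigma_3)g=f'(\phi)g$ with $\omega\ge E/2$, and let $g\in L^2$, or $g\in L^\infty$ if $\omega=E$. Use the above kernel for the first component, and $-\partial_x^2+V+E+\omega\ge E/2$ for the second. This gives $\|\phi^pg\|_{L^2}\lesssim x_0^Ce^{-cx_0}\|\phi^pg\|_{L^2}$, so $g=0$. The case $\omega\le-E/2$ is symmetric, and nonreal $\omega$ are excluded by \eqref{coercive}. Finally, by perturbation from $\sigma_3(-\partial_x^2+V+E)$, the eigenvalues in $|\omega|<E/2$ have total multiplicity four. The generalized kernel accounts for all of them.
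\end{proof}

\section{Approximate periodic solutions}

Let $I=(h,m)$ range over a small compact neighbourhood $\mathcal I$ of $[h_-,h_+]\times\{\mu\}$. Let $y^0(I,\varphi)=(a^0,b^0,m)$ be the periodic solution of \eqref{duffing} with energy $h$ and with $m$ in place of $\mu$. We parametrize it by an angle $\varphi\in\R/2\pi\mathbb Z$, so that $\nu_0(I)\partial_\varphi y^0=F_0(y^0)$ and $b^0(I,0)=0$. It is holomorphic for $|\Im\varphi|<s:=\nu_0\tau$, where $\tau=\tau(I)$ is given by \eqref{tau}. Fourier series are written as $g=\sum g_ne^{-in\varphi}$.

Fix $0<\kappa\le\frac1{100}E\min_{\mathcal I}\tau$, and set
\begin{equation}\label{r}
r=r(I)=e^{-(E\tau(I)-\kappa)/\e}.
\end{equation}
Choose $E_1\in(\frac34E,E)$ with $E_1^2\tau/E>E\tau-\kappa$ on $\mathcal I$. Choose an even cutoff $\Xi\in C_c^\infty(-E,E)$ equal to $1$ on $[-E_1,E_1]$. Then fix a small $d>0$ such that $|\omega|<E-9d^2$ on the support of $\Xi$ and $\sqrt E+d<\min(d_V,\frac65\sqrt E)$. Constants may depend on these choices, but not on $\e$ or $I$. In this section, functions of $x$ are measured in $X_{3d}$ unless stated otherwise.

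\subsection{An almost invariant manifold}

We look for a frequency $\nu$ and periodic functions $Y=(\e a,\e^2b,\e^2m)$ and $\eta$ such that
\begin{equation}\label{cut}
\partial_tY=F_0(Y)+F(Y,\eta),\qquad\eta_n=\Xi(\omega_n)\cR(\omega_n)G(Y,\eta)_n,
\end{equation}
where $\omega_n=n\e\nu$ and $\partial_t=\omega_1\partial_\varphi$. Write $y=(a,b,m)$.

\begin{lemma}\label{outer}
For small $\e$, system \eqref{cut} has a solution depending smoothly on $I$, with the following property. Let $\sigma/s\in[0,1)$ be fixed. Then $\e^{-2}(\nu-\nu_0)$, $\e^{-2}(y-y^0)$, $\e^{-4}\eta$ and their derivatives in $(I,\varphi)$ are bounded in the norm $\sum\|g_n\|e^{\sigma|n|}$.
\end{lemma}

\begin{proof}
The norm is submultiplicative. By Lemma \ref{nf}, the second equation is a contraction for $\e^{-4}\eta$ with constant $O(\e)$. Its solution is smooth in $(y,\nu)$, uniformly in $\e$, because $(\omega\partial_\omega)^j(\Xi\cR)$ is bounded for each $j$. The first equation becomes $\nu\partial_\varphi y=F_0(y)+O(\e^2)$.

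We solve it for $(y,\nu)$ with $a,m$ even, $b$ odd, and $y(0)=y^0(0)$. By reversibility, the three equations have the opposite parities. Between these spaces, with one more derivative in the domain, $\partial_\varphi$ has index $-1$. With the extra unknown $\nu$, the linearization at $(y^0,\nu_0)$ has index zero.

If $(\tilde y,\tilde\nu)$ lies in its kernel, then $\tilde y=-(\tilde\nu/\nu_0)\varphi\,\partial_\varphi y^0$ by uniqueness for the initial value problem. This is periodic only if $\tilde\nu=0$. The implicit function theorem now applies locally in $I$. By uniqueness, the local solutions agree and do not depend on $\sigma$.
\end{proof}

From now on $\sigma=sE_1/E$. Since $s/\omega_1=\tau/\e+O(\e)$,
\begin{equation}\label{tails}
e^{-\sigma|n|}\lesssim r\ \text{ for }|\omega_n|\ge E_1,\qquad e^{-\sigma|n|}\lesssim r^{3/5}\ \text{ for }|\omega_n|\ge\Omega_0:=\tfrac35E .
\end{equation}
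The map $(I,\varphi)\mapsto y$ is a diffeomorphism onto a fixed-size neighbourhood of $\cK\times\{\mu\}$. Define $\Gamma(Y(I,\varphi))=\eta(I,\varphi)$. Then $\Gamma=O(\e^4)$, $\partial_Y\Gamma=O(\e^2)$, and by \eqref{tails},
\begin{equation}\label{invariance}
\partial_Y\Gamma\,\big(F_0(Y)+F(Y,\Gamma)\big)=\cL\Gamma+G(Y,\Gamma)+O(r).
\end{equation}

Let $\gamma_0(I)=O(\e^2)$ be the mean of $\gamma$ over the periodic solution, and let $\vartheta=O(\e)$ be the solution of $\partial_t\vartheta=\gamma-\gamma_0$ with zero mean. Put
$$
\cE(I)=E+\gamma_0,\qquad P(I,\varphi)=e^{i\vartheta}\big(\phi+v(Y,\eta)\big).
$$
Then $e^{i\cE t}P(I,\omega_1t)$ solves \eqref{NLS} with an error $O(r)$. The function $P-\phi$ and its derivatives in $(I,\varphi)$ are $O(\e)$ in the norm of Lemma \ref{outer}.

\subsection{Analysis near the complex poles}

We need the harmonics of $P$ with $\omega_n$ of order one. They are determined by the behaviour at a distance $\lambda=O(1)$ from the poles, measured in the original time. The corresponding submultiplicative norm is
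$$
\|g\|_\lambda=\sum_{n\in\mathbb Z}\|g_n\|e^{ns-\lambda\omega_n}.
$$

On the line $\Im\varphi=s$, the function $a^0$ has simple poles $\varphi_j+is$. There is one per period for dn. There are two for cn and sn, with $\varphi_2=\varphi_1+\pi$ and opposite residues. The next poles lie on $\Im\varphi=3s$. By \eqref{duffing}, the square of each residue in the variable $T$ is $-2/\beta$. Let $Y^0=(A^0,B^0,M^0)=(\e a^0,\e^2b^0,\e^2m)$. The residue theorem gives, for $n>0$ and a constant $c_*$ with $c_*^2=2/\beta$,
\begin{equation}\label{residue}
\begin{split}
A^0_n&=\e\nu_0c_*e^{-ns}\Big(\sum_j(-1)^{j-1}e^{in\varphi_j}+O(e^{-ns})\Big),\\
((A^0)^2)_n&=(\e\nu_0c_*)^2e^{-ns}\Big(n\sum_je^{in\varphi_j}+O(1)\Big).
\end{split}
\end{equation}

Take any sequence $\e\to0$ and $I=I_\e\in\mathcal I$, and let $\Omega>0$. For $\hat g\in L^1(0,\Omega)$, define
$$
(S\hat g)_n=e^{-ns}\sum_je^{in\varphi_j}\mathcal P^{j-1}\int_{\omega_{n-1}}^{\omega_n}\hat g(\omega)\,d\omega,\qquad0<\omega_n\le\Omega .
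$$
We say that a family of periodic functions $g$ has the {\em profile} $\hat g$ on $(0,\Omega)$ if $\|g\|_\lambda$ is bounded for some fixed $\lambda$, and
$$
\sum_n\|g_n\|\to0,\qquad\sum_{0<\omega_n\le\Omega}e^{ns}\|g_n-(S\hat g)_n\|\to0 .
$$
By \eqref{residue}, $Y^0$ has the profile $\hat Y^0=(c_*,-i\omega c_*,0)$. In the next lemma, products and multipliers are assumed to commute with $\mathcal P$.

\begin{lemma}\label{profiles}
{\rm (a)} The profile of a product is the convolution $\int_0^\omega\hat g_1(\omega')\hat g_2(\omega-\omega')d\omega'$ of the profiles.

{\rm (b)} Let $\mathsf m_\e(\omega)$ be uniformly bounded multipliers that converge uniformly on $(0,\Omega)$ to a piecewise continuous $\mathsf m$. Then $(\mathsf m_\e(\omega_n)g_n)$ has the profile $\mathsf m\hat g$.

{\rm (c)} If $\sum_{\omega_n\in J}e^{ns}\|g_n\|\to0$ for an interval $J\subset(0,\Omega]$, then $\hat g=0$ almost everywhere on $J$.
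\end{lemma}

\begin{proof}
The norm of $S$, from $L^1$ to the weighted $\ell^1$ space, is at most $2$. It is therefore enough to check the properties of $S$ on continuous functions. Then (b) follows from uniform continuity.

In (a), the terms in which a factor has a nonpositive index contribute at most $\|g_1\|_\lambda\sum\|g_{2,n}\|+\|g_2\|_\lambda\sum\|g_{1,n}\|\to0$. Among the other terms, those coming from the same pole form Riemann sums for the convolution. Those coming from different poles form Riemann sums with alternating signs, which tend to zero.

In (c), the sum tends to $\int_J\|\hat g\|d\omega$ for one pole, and to $\frac12\int_J(\|\hat g+\mathcal P\hat g\|+\|\hat g-\mathcal P\hat g\|)d\omega$ for two.
\end{proof}

Part (a) extends to power series without a constant term that converge in $\|\cdot\|_\lambda$ uniformly in $\e$. Whenever such a series is applied to profiles, its products are understood as convolutions.

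\begin{lemma}\label{inner}
There are $\lambda_0>0$ and a function $\hat P$, holomorphic for $|\omega|<\frac58E$ with values in $X_{d_1}$, $d_1=\frac35\sqrt E$, such that:

{\rm (a)} $\|P-\phi\|_\lambda\le C/\lambda$ for each $\lambda\ge\lambda_0$ and small $\e$, with $C$ independent of $\lambda$;

{\rm (b)} $P-\phi$ has the profile $\hat P$ on $(0,\Omega_0)$;

{\rm (c)} the part of $\hat P(0)$ that is odd in $x$ equals $c_*(\psi,\psi)$.
\end{lemma}

\begin{proof}
{\em Step 1: a contraction estimate.} The number $|\sum_je^{in\varphi_j}|$ equals $1$ or $1+(-1)^n$. Hence \eqref{residue} gives $3|\beta|\,\|(A^0)^2\|_\lambda\le6\lambda^{-2}+C\e/\lambda$ for $1\le\lambda\le\lambda_1:=c_1/\e$, where $c_1>0$ is small. Decreasing $c_1$, we have in this range
\begin{equation}\label{reference}
\lambda\|A^0\|_\lambda+\lambda^2\|B^0\|_\lambda+\lambda^2\|M^0\|_\lambda\le C,\qquad\|\alpha M^0-3\beta(A^0)^2\|_\lambda\le7\lambda^{-2}.
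\end{equation}
Introduce
$$
[Y]_\lambda=\max\big(2\lambda^3\|A\|_\lambda,\ \lambda^4\|B\|_\lambda,\ C_1\lambda^4\|M\|_\lambda\big),\qquad[Y]'_\lambda=\lambda\big[(\tfrac13A,\tfrac14B,\tfrac14M)\big]_\lambda .
$$
By \eqref{reference}, the derivative $F_0'(Y^0)$, acting from $[\cdot]_\lambda$ to $[\cdot]'_\lambda$, has norm at most $\max(\frac23,\frac78+C/C_1)$. Fix $C_1$ so that this is at most $0.88$.

Consider the ball $[Y-Y^0]_\lambda\le3K$, with $\lambda\ge\lambda_0(K)$ large. On it, a monomial in $Y$ of weight $j$ has norm $O(\lambda^{-j})$, and Lipschitz constant $O(\lambda^{-j-2})$ with respect to $[\cdot]_\lambda$. By Lemma \ref{nf}, the second equation of \eqref{cut} has a unique small solution $\eta[Y]$, which obeys the same bounds with $j=4$. Put $\cF(Y)=F_0(Y)+F(Y,\eta[Y])$. The term $F$ and the variation of $F_0'$ over the ball add $O((1+K)\lambda^{-2})$ to the above norm. Therefore, on the ball,
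\begin{equation}\label{contraction}
[\cF(Y)-\cF(\tilde Y)]'_\lambda\le0.9\,[Y-\tilde Y]_\lambda,\qquad[\cF(Y^0)-\partial_tY^0]'_\lambda\le C_2,
\end{equation}
with $C_2$ independent of $K$. For the second bound we also used $\partial_tY^0=(1+O(\e^2))F_0(Y^0)$ and $\e\lambda\le c_1$. The derivation applies in any commutative normed algebra in which \eqref{reference} holds and $\cR$ is bounded. We use two more such algebras below.

{\em Step 2: proof of (a).} We have $|\partial_\lambda\|g\|_\lambda|\le\|\partial_tg\|_\lambda$. Integration shows that
\begin{equation}\label{integrate}
[\tilde Y]_\lambda\le\max\Big([\tilde Y]_{\lambda_1},\ \sup_{\lambda\le\lambda'\le\lambda_1}[\partial_t\tilde Y]'_{\lambda'}\Big)
\end{equation}
for any $\tilde Y$. Let $Y$ be the solution of Lemma \ref{outer}. That lemma bounds $[Y-Y^0]_{\lambda_1}$ uniformly in $\e$. Choose $K$ larger than twice this bound and larger than $20C_2$.

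If $[Y-Y^0]_{\lambda'}\le K$ for $\lambda'\in[\lambda,\lambda_1]$, then \eqref{contraction} and \eqref{integrate} improve the bound to $0.95K$. Here $\eta=\eta[Y]$ by continuity in $\lambda'$, since $\eta$ is a trigonometric polynomial. The set of such $\lambda$ is closed in $[\lambda_0,\lambda_1]$ by Fatou's lemma. It is also open. Indeed, $\eta$ is entire in $\varphi$ and $Y$ is a small solution of an analytic differential equation, so $Y$ extends beyond the line $\Im\varphi=s-\lambda\omega_1$. Thus the bound holds on all of $[\lambda_0,\lambda_1]$.

It follows that $\|v\|_\lambda\lesssim\lambda^{-1}$ and $\|\gamma\|_\lambda\lesssim\lambda^{-2}$. One more integration gives $\|\vartheta\|_\lambda\lesssim\e+\lambda^{-1}$, which proves (a).

{\em Step 3: the limit problem.} Consider the algebra of holomorphic functions on $|\omega|<\frac58E$, with convolution as the product, with $\partial_t=-i\omega$, and with the complete norms
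$$
\|\hat g\|_\lambda=\sup_{|z|=1}\int_0^{5E/8}\|\hat g(z\omega)\|e^{-\lambda\omega}d\omega .
$$
Here we measure functions of $x$ in $X_{d_1}$ and omit $\Xi$. Lemma \ref{resolvent}(a) allows this because $d_1^2<\frac38E$. The element $\hat Y^0$ satisfies \eqref{reference} for all $\lambda$, and $\partial_t\hat Y^0=F_0(\hat Y^0)$ because $c_*^2=2/\beta$.

If $\|\hat g\|_\lambda=O(\lambda^{-2})$ as $\lambda\to\infty$, then $\hat g(0)=0$ and $\|\hat g/\omega\|_\lambda\le\int_\lambda^\infty\|\hat g\|_{\lambda'}d\lambda'$. By \eqref{contraction}, the map $\hat Y\mapsto i\omega^{-1}\cF(\hat Y)$ is therefore a contraction of the set $\sup_{\lambda\ge\lambda_0}[\hat Y-\hat Y^0]_\lambda\le K$. Let $\hat Y$ be its fixed point and $\hat\eta=\eta[\hat Y]$. Define $\hat\gamma$ by the series for $\gamma$, put $\hat\vartheta=i\hat\gamma/\omega$, and define $\hat P$ by the series for $P-\phi$.

At $\omega=0$, we have $\hat A=c_*$, whereas $\hat B$, $\hat M$, $\hat\eta$ and all convolutions vanish. So $\hat P(0)=c_*(\psi,\psi)+i\hat\vartheta(0)(\phi,-\phi)$, which proves (c).

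{\em Step 4: proof of (b).} Use the algebra of sequences indexed by $0<\omega_n\le\Omega_0$, with truncated convolution and the norms $\|\cdot\|_\lambda$. For fixed $\lambda\ge\lambda_0$ and small $\e$, the truncation of $Y^0$ satisfies \eqref{reference}. Both $S\hat Y$ and the truncation of $Y$ lie in the ball of radius $3K$ around it. By the proof of Lemma \ref{profiles}, $(S\hat Y,S\hat\eta)$ and the truncation of $(Y,\eta)$ solve \eqref{cut} in this algebra up to $o(1)$. Hence
$$
\Delta:=\sup_{\lambda\ge\lambda_0}\limsup_{\e\to0}[Y-S\hat Y]_\lambda<\infty,\qquad\limsup_{\e\to0}[\partial_t(Y-S\hat Y)]'_\lambda\le0.9\,\Delta .
$$
Integrate each component over $[\lambda,\lambda']$, let $\e\to0$, and then let $\lambda'\to\infty$. This gives $\Delta\le0.9\,\Delta$, so $\Delta=0$.

Thus $Y,\eta,\gamma$ have the profiles $\hat Y,\hat\eta,\hat\gamma$. For $\vartheta_n=i\gamma_n/\omega_n$, Lemma \ref{profiles}(b) applies to the frequencies $\omega_n\ge\omega_*$, for any $\omega_*>0$. The lower frequencies contribute $O(\omega_*)$, by the bound on $\|\vartheta\|_{1/\omega_*}$. So $\vartheta$ has the profile $\hat\vartheta$, and (b) follows.
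\end{proof}

\subsection{Nonvanishing of the radiation}

Let $\Pi$ be the part of $P$ with $|\omega_n|\le\Omega_0$, and put $\cV=f'(\Pi)-f'(\phi)$. We define the outgoing response $D^*$ to $\Pi$, with values in $X_{-d}$, by $D^*_n=0$ for $|\omega_n|\le\Omega_0$ and
\begin{equation}\label{response}
D^*_n=R(\omega_n,\gamma_0)\big[\cN(\Pi-\phi)+\cV D^*\big]_n,\qquad|\omega_n|>\Omega_0 .
\end{equation}
The coefficients of a pair $(u,\bar u)$ with indices $\pm n$ have equal norms. Hence Lemma \ref{inner}(a) gives
\begin{equation}\label{smallV}
\sum_n\big(\|\cV_n\|+\|\cN(\Pi-\phi)_n\|\big)e^{(s-\lambda\omega_1)|n|}\le C/\lambda .
\end{equation}
We fix $\lambda$ large. Then \eqref{response} is solved by a Neumann series that converges in this weighted norm, uniformly in $\e$. For $k_n^2=\omega_n-\cE>0$, define the radiation amplitudes
$$
\mathsf a_n=\int_\R\frac{\sin k_nx}{k_n}\big[\cN(\Pi-\phi)+\cV D^*-\cW D^*\big]^{(1)}_ndx .
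$$

\begin{lemma}\label{nonzero}
If $E<\Omega_1<\Omega<\frac65E$, then
$$
\liminf_{\e\to0}\ \inf_{I\in\mathcal I}\sum_{\Omega_1\le\omega_n\le\Omega}e^{ns}|\mathsf a_n|>0 .
$$
\end{lemma}

\begin{proof}
Suppose that the sum tends to zero along a sequence $(\e,I_\e)$.

Fix $\omega_*>0$. The approximate equation for $P$ gives $P_n=R(\omega_n,\gamma_0)\cN(P-\phi)_n+O(r)$ for $\omega_*\le\omega_n\le\Omega_0$, and $re^{ns}$ is exponentially small in this range. By Lemmas \ref{profiles} and \ref{inner},
\begin{equation}\label{Phat}
\hat P(\omega)=R(\omega,0)\,\cN(\hat P)(\omega)
\end{equation}
for $0<\omega\le\Omega_0$. By analytic continuation, \eqref{Phat} holds for $0<|\omega|\le\Omega_0$, $\Im\omega\ge0$.

Let $\Sigma=\{z:0<|z|\le1,\ 0\le\arg z\le\pi/4\}$. Denote by $\cN_z$ the polynomial $\cN$ with each product replaced by $z$ times the convolution. For $z\in\Sigma$, define $U_z$ on $[0,\Omega]$ by
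\begin{equation}\label{volterra}
\begin{aligned}
U_z(\omega)&=\hat P(z\omega),&&0\le\omega\le\Omega_0,\\
U_z(\omega)&=R(z\omega,0)\,\cN_z(U_z)(\omega),&&\Omega_0<\omega\le\Omega .
\end{aligned}
\end{equation}
Since $\Omega<2\Omega_0$, at most one factor in each convolution has frequency above $\Omega_0$. Thus \eqref{volterra} is a linear Volterra equation in $X_{-d}$ with a bounded kernel. Its unique solution is continuous on $(\Omega_0,\Omega]$, continuous in $z\in\Sigma$, and holomorphic in the interior of $\Sigma$. By \eqref{Phat} and uniqueness,
\begin{equation}\label{rays}
U_z(\omega)=U_1(z\omega)\ \text{ for }0<z\le1,\qquad U_z(\omega)=\hat P(z\omega)\ \text{ for }|z|\le\tfrac12 .
\end{equation}

Now put
$$
\mathsf a(z)=\int_\R\frac{\sin kx}k\big[\cN_z(U_z)-\cW U_z\big]^{(1)}(x,\Omega)\,dx,\qquad k^2=z\Omega-E .
$$
Each monomial in $\cN(v)$ has total degree $2p+1\ge3$ in $(\phi,v)$, so at least two of its factors lie in $X_{d_1}$. The bracket therefore decays at the rate $\min(2d_1,d_V)-d>\sqrt E$. On the other hand, $|k|\le\sqrt E$ for $z\in\Sigma$. Hence $\mathsf a$ is continuous on $\Sigma$ and holomorphic in its interior.

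Apply Lemma \ref{profiles}(a),(b) to each term of the Neumann series for \eqref{response}. This shows that $\Pi-\phi+D^*$ has the profile $U_1$ on $(0,\Omega)$. By \eqref{rays}, the sequence $\mathsf a_n$ restricted to $[\Omega_1,\Omega]$ has the profile $\mathsf a(\omega/\Omega)$ there, with $\mathcal P$ acting as $-1$. Our assumption and Lemma \ref{profiles}(c) give $\mathsf a=0$ on $[\Omega_1/\Omega,1]$. By Schwarz reflection, $\mathsf a=0$ on $\Sigma$.

Finally, let $z\to0$ in the second identity \eqref{rays}. The convolutions vanish in the limit, and only the odd part of $\hat P(0)$ contributes. By Lemma \ref{inner}(c) and $L_+\psi=0$,
$$
\lim_{z\to0}\mathsf a(z)=c_*\int_\R\frac{\sinh\sqrt Ex}{\sqrt E}\,(E\psi-\psi'')\,dx=2c_*\lim_{x\to\infty}e^{\sqrt Ex}\psi(x).
$$
The last limit is not zero, because $\psi$ is a nonzero multiple of the Jost solution of $L_+\psi=0$. This is a contradiction.
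\end{proof}

\section{Time-dependent solutions}

Let $\Psi$ be a solution with data \eqref{data}, and let $t<T_\e$. By Lemma \ref{conserved}, $Y(t)$ has coordinates $(I(t),\varphi(t))$ with $I(t)=(h(t),\mu)+O(\e)$. Set
$$
Z=\eta-\Gamma(Y),\qquad\Theta=\theta-\vartheta(I,\varphi),\qquad r(t)=r(I(t)),\qquad\|Z\|_-=\|Z\|_{X_{-d}} .
$$
Then $Z=P_cZ$, $\|Z\|_{H^1}\lesssim\e^2$, and $\Psi=e^{i\Theta}P(I,\varphi)+e^{i\theta}Z$. We claim that
\begin{gather}
Z_t=\cL Z-i\gamma Z+if(Z)+G_Z,\qquad\|G_Z\|_{X_{2d}}\lesssim\e\|Z\|_-+r,\qquad\gamma=O(\e^2),\label{Zeq}\\
|\dot I|+|\dot\varphi-\omega_1(I)|+|\dot\Theta-\cE(I)|\lesssim\e^{-1}\|Z\|_- .\label{modeq}
\end{gather}
Indeed, let $v^0=v(Y,\Gamma)=O_{X_{3d}}(\e)$. Every monomial in $\cN(v^0+Z)-\cN(v^0)-f(Z)$ contains $Z$, contains $\phi$ or $v^0$, and is at least quadratic in $(v^0,Z)$. So it is $O(\e\|Z\|_-)$ in $X_{2d}$. The functions $F$, $\gamma$ and the projection $1-P_c$ involve only pairings with localized functions, and the resulting differences are also $O(\e\|Z\|_-)$. Now \eqref{Zeq} follows from \eqref{invariance}. For \eqref{modeq}, note that $F_0+F(\cdot,\Gamma)$ is the vector field $\omega_1\partial_\varphi$, and that the derivative of $Y\mapsto(I,\varphi)$ is $O(\e^{-2})$.

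\subsection{Upper bounds for the remainder}

For $\ell\ge1$ and $T<T_\e$, put
$$
\zeta=e^{-|x|/\ell},\qquad\cD_\ell=\|(\zeta Z)_x\|_{L^2}+\|Z\|_-,\qquad\cZ=\sup_{[0,T]}\|Z\|_{H^1},\qquad\mathsf r^2=\int_0^Tr(t)^2dt .
$$
We have $|\zeta Z|\lesssim(1+|x|)^{1/2}\cD_\ell$ and $\zeta|Z_x|\le|(\zeta Z)_x|+|\zeta Z|/\ell$. Let $\rho_K(x)=\rho(x/K)$, where $\rho\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. For $\max(1,2/d)\le K\le\ell$, these bounds give
\begin{equation}\label{local}
\|Z_x\|_{L^2(|x|<2K)}+K^{-1}\|Z\|_{L^2(|x|<2K)}+K^{1/2}\|(1-\rho_K)Z\|_-\lesssim\cD_\ell .
\end{equation}

\begin{lemma}\label{decay}
There are $\ell_0,c_0,C_3>0$, independent of $\e$ and $T$, with the following property. Let $\ell\ge\ell_0$, and if $p=1$ assume also that $\ell\cZ^2\le c_0$. Then
\begin{equation}\label{virial}
\int_0^T\cD_\ell^2\,dt\le C_3\big(\ell\cZ^2+\mathsf r^2\big).
\end{equation}
Moreover, for all $p\ge1$ and $t\le T$,
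\begin{equation}\label{energy}
|Q(Z(t))-Q(Z(0))|\lesssim\e\cZ^2+\mathsf r\cZ+\mathsf r^2,\qquad\cZ\lesssim\|Z(0)\|_{H^1}+\mathsf r .
\end{equation}
\end{lemma}

\begin{proof}
The virial and energy identities below extend to $H^1$ solutions by the usual regularization. Let $\varpi(x)=\int_0^x\zeta^2$, so that $|\varpi|\le\min(|x|,\ell)$. By \eqref{Zeq},
$$
\frac d{dt}\Im\int\varpi\bar ZZ_x\,dx=2\|(\zeta Z)_x\|_{L^2}^2-\frac2\ell|Z(0,t)|^2-\frac p{p+1}\int\zeta^2|Z|^{2p+2}dx+O(\|Z\|_-^2+r^2),
$$
uniformly in $\ell$. The error comes from $\cW Z$ and $G_Z$. For $x>0$ we have $(\zeta|Z|^2)_x=2\Re\bar Z(\zeta Z)_x+\zeta|Z|^2/\ell$. Integrating from $x$ to $\infty$, and arguing symmetrically for $x<0$, we get
$$
\sup_x\zeta|Z|^2+\frac1\ell\int\zeta|Z|^2dx\lesssim\cZ\,\|(\zeta Z)_x\|_{L^2}.
$$
Thus $\int\zeta^2|Z|^{2p+2}dx$ is at most $C\cZ^{2p}\|(\zeta Z)_x\|^2_{L^2}$ if $p\ge2$, and at most $C\ell\cZ^2\|(\zeta Z)_x\|_{L^2}^2$ if $p=1$. In both cases it can be absorbed, and
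\begin{equation}\label{vir1}
\int_0^T\cD_\ell^2\,dt\lesssim\ell\cZ^2+\mathsf r^2+\int_0^T\|Z\|^2_-dt .
\end{equation}

To bound the last integral we may assume $T>2$. Let $w(t)$ be a cutoff supported in $[0,T]$ and equal to $1$ on $[1,T-1]$. The function $g=(\partial_t-\cL)(w\rho_KZ)$ is supported in $|x|\le2K$. By \eqref{Zeq} and \eqref{local},
$$
\|g\|_{L^2_x}\lesssim K^{-1}\cD_\ell+C_K\e\|Z\|_-+r+|w'|\cZ .
$$
Take the Fourier transform in $t$. Use Lemma \ref{resolvent}(a) for $|\omega|\le E/2$, Lemma \ref{resolvent}(b) for $|\omega|\ge E/2$, and $\|\cdot\|_{L^1}\lesssim K^{1/2}\|\cdot\|_{L^2}$ on the support. Plancherel's theorem gives $\|P_cw\rho_KZ\|_{L^2_tX_{-d}}\lesssim K^{1/2}\|g\|_{L^2_{t,x}}$. Since $Z=P_c\rho_KZ+P_c(1-\rho_K)Z$, we conclude with \eqref{local} that
$$
\int_0^T\|Z\|_-^2dt\le\Big(\frac CK+C_K\e^2\Big)\int_0^T\cD_\ell^2\,dt+C_K(\cZ^2+\mathsf r^2).
$$
Fix $K=\ell_0$ large, and then take $\e$ small. Together with \eqref{vir1}, this proves \eqref{virial}.

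The functional $\mathcal H(Z)=Q(Z)-\frac1{p+1}\int|Z|^{2p+2}dx$ is conserved by $Z_t=\cL Z+if(Z)$. Its derivative in the direction $iZ$ is $O(\|Z\|_-^2)$, because only the localized part of $Q$ breaks phase invariance. Hence $|\frac d{dt}\mathcal H(Z)|\lesssim\e\|Z\|_-^2+r\|Z\|_-$. Estimate \eqref{virial} with $\ell=\ell_0$ is available for every $p$, and it gives the first bound in \eqref{energy}. The second follows from \eqref{coercive}.
\end{proof}

\subsection{A lower bound for the remainder}

From now on $\ell=e^{4\kappa/\e}$. By the choice of $\kappa$, we have $\ell^{20}r\le1$.

\begin{lemma}\label{window}
For small $\e$, every interval $J\subset[0,T_\e)$ of length $\ell^2$ satisfies
$$
\int_J\cD_\ell^2\,dt\ge2C_3\int_Jr(t)^2dt .
$$
\end{lemma}

\begin{proof}
Suppose that the inequality fails on $J=[t_0,t_0+\ell^2]$. We show that the amplitudes $\mathsf a_n$ at $I_0=I(t_0)$ are then too small for Lemma \ref{nonzero}.

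{\em Step 1: the parameters are almost frozen.} We have $\int_J\cD_\ell\,dt\lesssim\ell^2\max_Jr$. By \eqref{modeq}, $I$ varies by less than $\e$ on $J$, so $r(t)\asymp r(I_0)$. Below, $r,\tau,s,\omega_n,\cE,P,\Pi$ are taken at $I_0$. The averages of $\cD_\ell$ and $\cD_\ell^2$ over $J$ are $O(r)$ and $O(r^2)$.

Shift the time and the phase so that
$$
q(t)=(I-I_0,\ \varphi-\omega_1t,\ \Theta-\cE t)
$$
vanishes at $t_0$. By \eqref{modeq},
$$
\dot q=\mathsf Nq+O(\e^{-1}\|Z\|_-+|I-I_0|^2),
$$
where $\mathsf N$ is a constant matrix with $\mathsf N^2=0$ and $|\mathsf N|\lesssim\e$. In particular, $|I-I_0|\lesssim\e^{-1}\ell^2r$ and $|q|\lesssim\ell^4r$ on $J$. Put $P^1=(\partial_IP,\partial_\varphi P,iP)$ and $\tilde Z=e^{i(\theta-\cE t)}Z$. Then
\begin{equation}\label{D}
D:=e^{-i\cE t}\Psi-\Pi=(P-\Pi)+q\cdot P^1+\tilde Z+O_{X_{3d}}(\ell^8r^2),
\end{equation}
where the periodic functions are evaluated at $\varphi=\omega_1t$.

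{\em Step 2: Fourier coefficients on $J$.} Fix $w\in C_c^\infty(0,1)$ with $\int w=1$. Define
$$
\langle g\rangle_n^j=\ell^{-2}\int w^{(j)}\Big(\frac{t-t_0}{\ell^2}\Big)g(t)e^{i\omega_nt}dt,\qquad\text{so that}\qquad\langle\dot g\rangle^j_n=-i\omega_n\langle g\rangle_n^j-\ell^{-2}\langle g\rangle_n^{j+1}.
$$
For a periodic $g$ with summable coefficients, $\langle g\rangle^0_n=g_n$ and $\langle g\rangle^1_n=0$, up to errors smaller than any power of $(\e\ell^2)^{-1}$. These errors are $O(r^2)$, and we omit them. We also omit terms of size $e^{-d\ell}$ that come from cutting off localized functions.

For $n\ne0$ we have $|(i\omega_n+\mathsf N)^{-1}|\lesssim\e^{-1}$, and so $|\langle q\rangle^j_n|\lesssim\e^{-2}r+\e^{-1}\ell^{-2}|\langle q\rangle_n^{j+1}|$. Three iterations give $|\langle q\rangle^1_n|\lesssim\e^{-2}r$. Together with $|\langle q\rangle_0^1|\lesssim\ell^4r$ and \eqref{tails}, this yields
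\begin{equation}\label{qP}
\|\langle q\cdot P^1\rangle^1_n\|_{X_{3d}}\lesssim\e^{-2}r+\ell^4r^{8/5},\qquad|\omega_n|>\Omega_0 .
\end{equation}

Set $D_n=\rho_\ell\langle D\rangle^0_n$. By \eqref{D},
\begin{equation}\label{low}
\|D_n\|_-\lesssim\ell^4r,\qquad|\omega_n|\le\Omega_0 .
\end{equation}
Up to a localized trigonometric polynomial with frequencies $|\omega_n|\le\Omega_0$, equation \eqref{NLS} reads
$$
(-\partial_x^2+\cE+\cW-i\sigma_3\partial_t)D=\cN(\Pi-\phi)+\cV D+O(|D|^2).
$$
We claim that, uniformly for $|\omega_n|>\Omega_0$,
\begin{equation}\label{high}
(-\partial_x^2+\cE+\cW-\omega_n\sigma_3)D_n=\cN(\Pi-\phi)_n+\sum_{n'}\cV_{n-n'}D_{n'}+O_{L^1}(\ell^{-1/2}r).
\end{equation}
There are three error terms, which we estimate using \eqref{local} with $K=\ell$.
\begin{itemize}
\item The commutator $[\partial_x^2,\rho_\ell]\langle\tilde Z\rangle_n^0$ is $O(\ell^{-1/2}r)$ in $L^1$.
\item In $\ell^{-2}\rho_\ell\langle D\rangle^1_n$, the part $\tilde Z$ gives $O(\ell^{-2}\ell^{3/2}r)$. By \eqref{D} and \eqref{qP}, the other parts give $O(\ell^{-2}\e^{-2}r+\ell^2r^{8/5}+\ell^6r^2)$.
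\item By \eqref{tails} and \eqref{D}, the average of $\int\rho_\ell|D|^2dx$ over $J$ is $O(r^{6/5}+\ell^8r^2)$.
\end{itemize}
All these are $O(\ell^{-1/2}r)$, since $\ell^{20}r\le1$. This proves \eqref{high}.

{\em Step 3: comparison with the outgoing response.} Define $\Omega$ by $(\Omega-E)\max_{\mathcal I}\tau=\kappa/2$, and put $\Omega_1=(E+\Omega)/2$. The weights
$$
W_n=\exp\big[(s-\lambda\omega_1)\min(|n|,\Omega/\omega_1)\big]
$$
satisfy $W_n\le W_{n'}e^{(s-\lambda\omega_1)|n-n'|}$. By \eqref{r}, we have $W_n\ell^{-1/2}r\lesssim e^{-\kappa/(2\e)}$ for all $n$, and $W_n\ell^4r\lesssim e^{-\kappa/(2\e)}$ for $|\omega_n|\le\Omega_0$.

Each $D_n$ has compact support, so we may apply $R(\omega_n,\gamma_0)$ to \eqref{high} and subtract \eqref{response}. The quantity $\sup_nW_n\|D_n-D^*_n\|_-$ is finite. By \eqref{smallV} and \eqref{low}, it is at most $C/\lambda$ times itself plus $Ce^{-\kappa/(2\e)}$. Since $\lambda$ is large,
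$$
\sup_nW_n\|D_n-D_n^*\|_-\lesssim e^{-\kappa/(2\e)} .
$$
For $\Omega_1\le\omega_n\le\Omega$, integrate the first component of \eqref{high} against $k_n^{-1}\sin k_nx$. The term $(-\partial_x^2-k_n^2)D_n^{(1)}$ gives zero, again because of the compact support. Replace $D$ by $D^*$ in the other terms. Since $W_n\asymp e^{ns}$ in this range, we obtain $e^{ns}|\mathsf a_n|\lesssim e^{-\kappa/(2\e)}$. There are only $O(1/\e)$ such indices, so this contradicts Lemma \ref{nonzero} when $\e$ is small.
\end{proof}

\subsection{Completion of the proofs of Theorems \ref{main} and \ref{rate}}

We may assume that $\delta$ is small. Take $\kappa=\delta/8$, so that $\ell^2=e^{\delta/\e}$. Since $I(t)=(h(t),\mu)+O(\e)$,
\begin{equation}\label{rh}
r(t)^2\asymp e^{-(2E\tau(h(t))-2\kappa)/\e}.
\end{equation}

{\em Theorem \ref{main}(i).} Let $T\le e^{(2E\tau(h_0)-\delta)/\e}$, and suppose that $|h(t)-h_0|\le\sqrt\e$ on $[0,T]$. By \eqref{rh}, $\mathsf r$ is exponentially small. Since $Q(\eta)=Q(Z)+O(\e^6)$, estimate \eqref{energy} shows that $Q(\eta)$ changes by $O(\e^5)$. Then \eqref{balance} gives $|h(t)-h_0|\lesssim\e$, which closes the continuity argument.

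By \eqref{virial} with $\ell_0$ in place of $\ell$, we have $\int_0^T\|Z\|_-^2dt\lesssim\e^4$. The integral of the right-hand side of \eqref{modeq} over an interval of length $1/\e$ is therefore $O(\sqrt\e)$. Since $I=(h_0,\mu)+O(\e)$ and $y=y^0(I,\varphi)+O(\e^2)$, the last assertion of (i) follows.

For the remaining statements, let $T<T_\e$ be a multiple of $\ell^2$. Sum Lemma \ref{window} over consecutive intervals and compare the result with \eqref{virial}. This gives
\begin{equation}\label{final}
\ell\cZ^2\ge\mathsf r^2\quad\text{if }p\ge2,\qquad\ell\cZ^2\ge\min(c_0,\mathsf r^2)\quad\text{if }p=1 .
\end{equation}

{\em Theorem \ref{rate}.} In the stated range of times, part (i) and \eqref{rh} give $\mathsf r^2\asymp Te^{-(2E\tau(h_0)-2\kappa)/\e}\ll1$. The upper bound follows from \eqref{energy}. For the lower bound, take the largest multiple $T\le t$ of $\ell^2$, so that $T\ge t/2$. Then \eqref{final} gives $\cZ^2\gtrsim te^{-(2E\tau(h_0)+2\kappa)/\e}$.

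{\em Theorem \ref{main}(ii).} Since $\cZ\le1$, estimates \eqref{rh} and \eqref{final} give
\begin{equation}\label{upper}
T_\e\le\ell^2+C\ell\exp\Big[\frac{2E}\e\sup_{t<T_\e}\tau(h(t))\Big],
\end{equation}
which implies (ii).

{\em Theorem \ref{main}(iii).} By \eqref{balance} and $Q\ge0$, we have $h(t)\le h_0+o(1)$ up to the time $T_\e$. Hence $h(T_\e)=h_-$, and \eqref{upper} gives $\limsup\e\log T_\e\le2E\max_{[h_-,h_0]}\tau+\delta$.

Conversely, fix $h_1\in(h_-,h_0]$. At the first time when $h(t)=h_1$, Lemma \ref{conserved} shows that the solution satisfies \eqref{data} with $h_1$ in place of $h_0$ and with a constant $C_0$ independent of $\e$. Part (i), applied from that time, gives $\liminf\e\log T_\e\ge2E\tau(h_1)-\delta$. Since $h_1$ and $\delta$ are arbitrary, (iii) follows. \qed

\end{document}
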